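\documentclass[a4paper]{article}

\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[round,comma,authoryear]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}{Condition}
\newtheorem{remark}{Remark}

\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\argmin}{\operatorname*{\arg\min}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\betaL}{\hat\beta_{\text{\tiny L}}}
\newcommand{\betaLS}{\hat\beta_{\text{\tiny LS}}}
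\newcommand{\uLS}{\hat u_{\text{\tiny LS}}}

\begin{document}

\title{A Nonlinear Gaussian Correlation Inequality\\ and Confidence Sets Based on the Lasso}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the image of a standard Gaussian vector under an odd
1-Lipschitz map falls into every symmetric convex set with at least the
standard Gaussian probability. For several such maps of the same vector,
the joint probability is at least the product of the Gaussian measures of
the sets. Without any symmetry, the same bounds hold for suitable
translates of the sets. Anderson's covariance comparison, \v{S}id\'ak's
inequality and Royen's Gaussian correlation inequality are linear special
cases. We obtain these results from a nonlinear inverse Brascamp--Lieb
inequality, whose proof combines a Morse index estimate with the
Borsuk--Ulam theorem. In linear regression, it follows that every
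symmetric convex least-squares confidence region, when moved to the Lasso
estimator, has exactly its nominal minimal coverage for a non-random
pseudo-true value, for all designs of full rank and all tuning parameters.
We also construct regions for the true parameter that are uniformly valid
over sparse parameter spaces, and we treat unknown error variance,
data-driven tuning and non-Gaussian errors.
\end{abstract}

\section{Introduction} \label{sec:intro}

The Lasso estimator of \cite{Tib96} selects variables and estimates
coefficients in one step. As a consequence it is nonlinear in the data,
and its error distribution changes with the unknown parameter, even in
large samples \citep{PL09}. This makes its uncertainty hard to quantify.

For orthogonal designs, \cite{PS10} show that valid intervals centered at
the Lasso are longer than those centered at the least-squares (LS)
estimator. \cite{ES18} treat general designs of full column rank. They
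compute the minimal coverage probability for a class of shapes that
includes the LS ellipse, and find that this ellipse has to be enlarged.
\cite{KSK23} carry the approach over to mixed models. Another line of work
replaces the true parameter by a pseudo-true value, see \cite{Berk13} and
\cite{Lee16}.

The least favorable parameters in \cite{ES18} have only large components,
and there the Lasso is merely a shifted LS estimator. Their formula
therefore does not tell us how variable the Lasso is at parameters where
it actually selects a model, and they point out that their theory yields
no expression for the minimal coverage over a sparse parameter space. Does
selection make the estimator less concentrated than the LS estimator, or
is bias the only price? After standardization, the Lasso error is a
1-Lipschitz function of a standard Gaussian vector. We are thus led to a
basic question about the Gaussian distribution: can a contraction make it
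less concentrated on a convex set?

\emph{In this paper we show that it cannot. If $Z$ is a standard Gaussian
vector, $T_1,\dots,T_k$ are odd 1-Lipschitz maps and $M_1,\dots,M_k$ are
symmetric convex sets, all of arbitrary dimensions, then}
\begin{equation} \label{eq:main}
P\big(T_1(Z) \in M_1,\dots,T_k(Z) \in M_k\big) \;\geq\;
\gamma(M_1)\cdots\gamma(M_k),
\end{equation}
\emph{where $\gamma$ denotes standard Gaussian measure. For arbitrary
1-Lipschitz maps and compact convex sets, the inequality holds after a
suitable translation of the sets.}

For linear maps, \eqref{eq:main} is due to \cite{And55} if $k=1$, and to
\cite{Kha67} and \cite{Sid67} if all maps are real-valued. When all $T_i$
equal the identity, it is the Gaussian correlation inequality proved by
\cite{Roy14}. We do not use these results to prove \eqref{eq:main}. The
difficulty with nonlinear maps is that the sets $T_i^{-1}(M_i)$ need not
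be convex or even connected, and that the law of $T_i(Z)$ need not be
unimodal. We localize the problem to smaller and smaller scales, at which
the maps become linear. The quantity to be bounded is not monotone under
this localization. We show, however, that it can move the wrong way at a
critical point only if that point has many directions of negative
curvature. A sphere of the right dimension can be steered around all such
points, and the Borsuk--Ulam theorem finishes the proof.

The paper proceeds as follows. Section~\ref{sec:setting} fixes the
notation. Section~\ref{sec:finite} states the two main theorems, and
Section~\ref{sec:construct} derives confidence sets from them.
Section~\ref{sec:ext} deals with unknown variance, data-driven tuning and
other estimators, and Section~\ref{sec:asymp} with large samples. We
summarize in Section~\ref{sec:conclusion}. The proofs are collected in
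Appendix~\ref{sec:proofs}.

The closest earlier work is of three kinds. First, for linear maps,
\cite{NT26} prove an inverse Brascamp--Lieb inequality for even
log-concave functions, \cite{Mil25} deduces Royen's theorem from it, and
\cite{NT25} extend both to centered functions and sets; see also
\cite{MNT26}. Second, for one nonlinear map and a \emph{Euclidean ball},
our inequality follows from the Gaussian waist theorem of \cite{Gro03}
(see also \citealp{Kla17}) and its version for odd maps in \cite{AK20}.
Those theorems concern neighborhoods of fibers of continuous maps, and
also rest on arguments of Borsuk--Ulam type. Third, for one nonlinear map
and a general convex set, the representation of $T(Z) - E\,T(Z)$ as an
average of two standard Gaussian vectors \citep[Lemma~2.4]{Song26} gives
the lower bound $2\gamma(M)-1$, which doubles the error probability and is
void for $\gamma(M) \leq 1/2$. As for the method, our localization follows
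the rule of the stochastic localization of \cite{Eld13}, although we use
it deterministically. Passing to small scales is also how \cite{BBBCF20}
prove a local nonlinear forward Brascamp--Lieb inequality. Pushing a
family of low dimension off critical points of high index is a classical
idea of min-max theory \citep{LS88}, and a derivative bound needed only at
extremal points drives the Gaussian comparison of \cite{Mul26}.

\section{Setting and assumptions} \label{sec:setting}

We write $\|\cdot\|$ for the Euclidean norm and the corresponding operator
norm, $I$ for an identity matrix and $\gamma$ for the standard Gaussian
measure, the dimension being clear from the context. Inequalities between
symmetric matrices refer to the positive semidefinite order. A map $T$ is
a \emph{contraction} if $\|T(z)-T(\tilde z)\| \leq \|z - \tilde z\|$ for
all $z,\tilde z$, and it is \emph{odd} if $T(-z) = -T(z)$. Its Jacobian is
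denoted by $DT$. A set $M$ is \emph{symmetric} if $M=-M$. All sets are
assumed to be Borel sets.

For the statistical results, we work with the linear model
$$
y = X\beta + \eps,
$$
where $X$ is a non-random $n \times p$ matrix of rank $p$ and, except in
Section~\ref{sec:asymp}, $\eps \sim N(0,\sigma^2 I)$ with $\sigma > 0$.
Given non-random tuning parameters $\lambda_{n,j} \geq 0$, the Lasso
estimator is
$$
\betaL = \argmin_{b \in \R^p} \|y - Xb\|^2 + 2\,\mathrm{pen}(b), \qquad
\mathrm{pen}(b) = \sum_{j=1}^p \lambda_{n,j}|b_j|.
$$
Following \cite{ES18}, we put $C_n = X'X/n$, $\lambda_n =
(\lambda_{n,1},\dots,\lambda_{n,p})'$, $\Lambda_n = \diag(\lambda_n)$,
$\hat u_n = n^{1/2}(\betaL - \beta)$ and $\uLS = n^{1/2}(\betaLS -
\beta)$, where $\betaLS$ is the LS estimator. The vector $Z_n =
\sigma^{-1}C_n^{1/2}\uLS$ is standard Gaussian. Completing the square in
the objective function gives
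\begin{equation} \label{eq:prox}
\hat u_n = \sigma C_n^{-1/2}T_\beta(Z_n), \qquad
T_\beta(z) = \argmin_{t \in \R^p} \|t - z\|^2 +
2\sigma^{-2}\,\mathrm{pen}\big(\beta + \sigma (nC_n)^{-1/2}t\big).
\end{equation}
Being the proximal map of a convex function, $T_\beta$ is a contraction
\citep{Mor65}. It is odd whenever $\mathrm{pen}(\beta + \cdot)$ is even.

\section{Finite-sample results} \label{sec:finite}

In this section $Z \sim N(0,I)$ takes values in $\R^q$, and $T_i: \R^q \to
\R^{m_i}$ for $i = 1,\dots,k$. The positive integers $q$, $k$ and $m_i$
are arbitrary. Our main result is the following.

\begin{theorem} \label{thm:main}
Let $T_1,\dots,T_k$ be contractions and let $M_i \subseteq \R^{m_i}$ be
convex.
\begin{enumerate}[label=(\alph*)]
\item If all $T_i$ are odd and all $M_i$ are symmetric, then
$$
P\big(T_i(Z) \in M_i \text{ for all } i\big) \geq \prod_{i=1}^k \gamma(M_i).
$$
\item If all $M_i$ are compact, then there are non-random $c_i \in
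\R^{m_i}$ such that
$$
P\big(T_i(Z) - c_i \in M_i \text{ for all } i\big) \geq \prod_{i=1}^k \gamma(M_i).
$$
\end{enumerate}
\end{theorem}

Equality holds in (a) when the $T_i$ pick out disjoint blocks of
coordinates. The choice $k=2$ with $T_1$ and $T_2$ the identity gives
$\gamma(M_1 \cap M_2) \geq \gamma(M_1)\gamma(M_2)$. The choice $m_i = 1$
gives a nonlinear form of \v{S}id\'ak's inequality: for odd 1-Lipschitz
functions $T_i:\R^q \to \R$ and $t_i \geq 0$,
$$
P\big(|T_i(Z)| \leq t_i \text{ for all } i\big) \geq
\prod_{i=1}^k \big(2\Phi(t_i) - 1\big),
$$
where $\Phi$ is the standard normal distribution function. For $k=1$, part
(b) says that a contraction cannot decrease the concentration function
$\sup_c P(\,\cdot - c \in M)$ of a Gaussian vector at any convex body.

\begin{remark} \label{rem:sharp}
Oddness in (a) cannot be weakened to $T(0) = 0$ or to $E\,T(Z) = 0$. For a
short interval $M$ around zero, counterexamples are $T(z) = \|z\|$ on
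$\R^2$ and $T(z) = \max(z,0) - (2\pi)^{-1/2}$ on $\R$, respectively. Nor
can $\gamma(M_i)$ be replaced by $P(T_i(Z) \in M_i)$. To see this, take
$q=1$, $M_1 = M_2 = \{0\}$, $T_1(z) = \operatorname{sgn}(z)(|z|-1)_+$ and
$T_2(z) = z(1-|z|)_+$.
\end{remark}

Theorem~\ref{thm:main} comes from a more general principle: a lower bound
of this type holds as soon as it holds for Gaussian functions and for the
linearizations of the maps. Let $\mathcal F_l$ be the class of upper
semicontinuous log-concave functions $f:\R^l \to [0,\infty)$ that tend to
zero at infinity and are not identically zero. It contains the indicators
of non-empty compact convex sets. For continuously differentiable maps
$T_i$ and exponents $r_i > 0$, define
\begin{equation} \label{eq:K}
K = \inf_{x \in \R^q}\ \inf_{B_1,\dots,B_k \geq 0}
\left(\frac{\prod_{i=1}^k \det(I + B_i)^{r_i}}
{\det\big(I + \sum_{i=1}^k r_i\, DT_i(x)'B_i\,DT_i(x)\big)}\right)^{1/2},
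\end{equation}
where $B_i$ ranges over the positive semidefinite $m_i \times m_i$
matrices.

\begin{theorem} \label{thm:BL}
Let $T_1,\dots,T_k$ be continuously differentiable, $r_i > 0$ and $f_i \in
\mathcal F_{m_i}$. Then there are $c_i \in \R^{m_i}$ such that
\begin{equation} \label{eq:BL}
E \prod_{i=1}^k f_i\big(T_i(Z) - c_i\big)^{r_i} \;\geq\;
K \prod_{i=1}^k \Big(\int f_i\,d\gamma\Big)^{r_i}.
\end{equation}
If all $T_i$ are odd and all $f_i$ are even, then \eqref{eq:BL} holds with
all $c_i = 0$.
\end{theorem}

For linear maps, $K$ is the constant found by testing the functions
$f_i(u) = \exp(-u'B_iu/2)$, and the even case is an instance of the
theorem of \cite{NT26} in the form given by \cite{Mil25}. Note that
Theorem~\ref{thm:BL} is global, and that the maps need not be close to
linear.

\section{Constructing the confidence sets} \label{sec:construct}

We return to the regression model. \emph{In this and the next two
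sections}, $M \subseteq \R^p$ is a non-random, compact, convex and
symmetric set. The LS region $\betaLS - n^{-1/2}M$ has coverage
probability $P(\uLS \in M)$. Examples are the usual ellipse, the box that
gives simultaneous intervals for the components, and polytopes that give
simultaneous intervals for a family of contrasts. We impose no relation
between $M$ and the design.

The first consequence of Theorem~\ref{thm:main} answers the question from
the introduction.

\begin{theorem} \label{thm:pseudo}
For each $\beta \in \R^p$ there is a non-random $\beta^* = \beta^*(\beta)
\in \R^p$ such that
$$
\inf_{\beta \in \R^p} P_\beta\big(\beta^* \in \betaL - n^{-1/2}M\big) =
P(\uLS \in M).
$$
No other non-random target yields a larger infimum.
\end{theorem}

Thus the Lasso is at least as concentrated around $\beta^*$ as the LS
estimator is around $\beta$. In this sense, the enlargement found by
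\cite{PS10} and \cite{ES18} is due to bias alone. The target $\beta^*$ is
not explicit, and it may depend on $M$, $X$, $\sigma$ and $\lambda_n$. The
following statement expresses the same fact without reference to a target.

\begin{proposition} \label{prop:rep}
Let $\tilde\beta_{\text{\tiny L}}$ be the Lasso estimator computed from an
independent copy of $y$. Then
$$
\inf_{\beta \in \R^p} P_\beta\big(\tilde\beta_{\text{\tiny L}} \in
\betaL - (2/n)^{1/2}M\big) = P(\uLS \in M).
$$
\end{proposition}

Next we cover the true parameter, under the assumption that it lies in
$$
\Theta_s = \{\beta \in \R^p : |\supp \beta| \leq s\},
$$
where $\supp\beta$ is the set of indices of non-zero components. For $J
\subseteq \{1,\dots,p\}$, let $C_{n,J}^-$ be the $p \times p$ matrix
obtained by inverting the $J \times J$ block of $C_n$ and setting all
other entries to zero. Define the symmetric polytope
$$
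\B_s = \conv\big\{n^{-1/2}C_{n,J}^-\Lambda_n d \;:\;
d \in \{-1,0,1\}^p,\ |\supp d| \leq s,\ J \supseteq \supp d\big\}.
$$

\begin{theorem} \label{thm:sparse}
For every $s \in \{0,\dots,p\}$,
$$
\inf_{\beta \in \Theta_s} P_\beta\big(\beta \in \betaL - n^{-1/2}(M + \B_s)\big)
\geq P(\uLS \in M).
$$
Moreover, every $z \in \B_s$ satisfies $z'C_nz \leq
s\,\|C_n^{-1}\|\max_j\lambda_{n,j}^2/n$.
\end{theorem}

So the LS region needs a correction only for the penalties on the non-zero
components of $\beta$. The bound on this correction is proportional to
$s$. In contrast, over the whole parameter space the relevant quantity in
\cite{ES18} is the maximum of $d'\Lambda_nC_n^{-1}\Lambda_nd/n$ over $d
\in \{-1,1\}^p$, which is at least $p\min_j\lambda_{n,j}^2/n$ when $C_n$
has unit diagonal. Theorem~\ref{thm:sparse} requires neither a lower bound
on the non-zero components nor a condition ensuring correct selection.

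\begin{remark}
Theorem~\ref{thm:sparse} is a lower bound, and we do not claim an exact
formula for the minimal coverage over $\Theta_s$. For $C_n = I$, however,
no smaller closed convex set can replace $\B_s$ for all $\sigma$ and $M$.
Indeed, at $\beta = -td$ with $t$ large, $\hat u_n$ tends to
$n^{-1/2}\Lambda_nd$ as $\sigma \to 0$, and we may take $M$ to be the ball
of radius $\sigma$.
\end{remark}

\section{Extensions and further considerations} \label{sec:ext}

\subsection{Unknown error variance}

Suppose that $n > p$ and let $\hat\sigma^2 = \|y - X\betaLS\|^2/(n-p)$. We
allow $\lambda_n$, and hence $\B_s$, to be a measurable function of
$\hat\sigma$.

\begin{corollary} \label{cor:var}
We have
$$
\inf_{\beta \in \Theta_s,\ \sigma > 0}
P_{\beta,\sigma}\big(\beta \in \betaL - n^{-1/2}(\hat\sigma M + \B_s)\big)
\geq P(\uLS/\hat\sigma \in M).
$$
\end{corollary}

The vector $\uLS/\hat\sigma$ has the central multivariate $t$-distribution
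with $n-p$ degrees of freedom and scale matrix $C_n^{-1}$, so the usual
critical values apply.

\subsection{Data-driven choice of the tuning parameter}

The product form of Theorem~\ref{thm:main} allows us to treat several
estimators at once. Let $\betaL^{(1)},\dots,\betaL^{(k)}$ be Lasso
estimators for $k$ non-random tuning vectors, with corresponding polytopes
$\B_s^{(i)}$. Let $\hat\imath \in \{1,\dots,k\}$ be selected from the data
by any rule, such as cross-validation.

\begin{corollary} \label{cor:tuning}
Let $0 < \alpha < 1$. If $P(\uLS \in M) \geq (1-\alpha)^{1/k}$, then
$$
\inf_{\beta \in \Theta_s} P_\beta\big(\beta \in \betaL^{(\hat\imath)} -
n^{-1/2}(M + \B_s^{(\hat\imath)})\big) \geq 1 - \alpha.
$$
\end{corollary}

\subsection{Other penalties and high dimensions}

The lower bounds in Theorem~\ref{thm:pseudo} and
Proposition~\ref{prop:rep} use only that $T_\beta$ in \eqref{eq:prox} is a
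contraction. They hold for every proper lower semicontinuous convex
penalty, including the group Lasso, the nuclear norm and convex
constraints. If $X$ has arbitrary rank, the fitted vector $X\betaL$ equals
$y$ minus the projection of $y$ onto the convex set $\{v : |(X'v)_j| \leq
\lambda_{n,j} \text{ for all } j\}$. This is again a contraction of $y$,
so Theorem~\ref{thm:main} applies to the fitted values also for $p > n$.

\section{Asymptotic framework} \label{sec:asymp}

We now drop normality. Let $p$ be fixed and let the errors be independent
and identically distributed with mean zero and variance $\sigma^2 \in
(0,\infty)$. Assume that $C_n$ converges to a positive definite matrix $C$
and that $\uLS$ converges in distribution to $\hat u \sim
N(0,\sigma^2C^{-1})$, as is the case in the setting of \cite{ES18}.

\begin{corollary} \label{cor:asymp}
For every sequence of non-random tuning vectors $\lambda_n$,
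\begin{align*}
\liminf_{n \to \infty}\ \inf_{\beta \in \R^p}\ \sup_{\beta^* \in \R^p}
P_\beta\big(\beta^* \in \betaL - n^{-1/2}M\big) & \geq P(\hat u \in M), \\
\liminf_{n \to \infty}\ \inf_{\beta \in \Theta_s}
P_\beta\big(\beta \in \betaL - n^{-1/2}(M + \B_s)\big) & \geq P(\hat u \in M).
\end{align*}
\end{corollary}

There is no need to distinguish between conservative and consistent
tuning. Under consistent tuning the uniform convergence rate of the Lasso
is slower than $n^{-1/2}$. Its fluctuations around a non-random center
nevertheless fit into the LS region.

\section{Summary and conclusion} \label{sec:conclusion}

We have shown that the inequalities of Anderson, \v{S}id\'ak and Royen
remain true when linear maps are replaced by odd contractions, and up to
translation when they are replaced by arbitrary contractions. This follows
from an inverse Brascamp--Lieb inequality whose constant is determined by
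the Jacobians of the maps. For convex penalized least squares, it means
that the estimator is never less concentrated than the LS estimator on any
convex body. For the Lasso it also gives confidence sets of arbitrary
symmetric convex shape, enlarged by an explicit polytope, that are valid
over sparse parameter spaces. We have not determined the cases of equality
in Theorem~\ref{thm:main} or the exact minimal coverage over $\Theta_s$.

\appendix
\section{Proofs} \label{sec:proofs}

We put $m = m_1 + \dots + m_k$ and $T = (T_1,\dots,T_k):\R^q \to \R^m$,
and write $\Sph^m$ for the unit sphere in $\R^{m+1}$. For $a > 0$, let
$\varphi_a$ be the density of $N(0,a^{-1}I)$ in the appropriate dimension.
We use the following classical results.

\begin{itemize}
\item If a probability density $e^{-V}$ with smooth $V$ satisfies
$\nabla^2V \geq A$ for a constant positive definite matrix $A$, then its
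covariance matrix is at most $A^{-1}$ \citep[Theorem~4.1]{BL76}.
\item Every continuous odd map from $\Sph^m$ to $\R^m$ has a zero (the
Borsuk--Ulam theorem).
\item If a continuous map $\Psi$ from a closed centered ball in $\R^m$ to
$\R^m$ satisfies $c'\Psi(c) > 0$ on the boundary, then it has a zero (a
form of Brouwer's theorem).
\end{itemize}

We also note that for $A \geq 0$ and a possibly rectangular matrix
$\Delta$ with $\|\Delta\| \leq 1$,
\begin{equation} \label{eq:det}
\det(I + \Delta'A\Delta) = \det(I + A^{1/2}\Delta\Delta'A^{1/2}) \leq \det(I + A).
\end{equation}

\subsection{Proofs for Section~\ref{sec:finite}}

We first prove Theorem~\ref{thm:BL} under the following regularity
condition, which is in force until we remove it by approximation.

\begin{condition} \label{cond:reg}
The map $T$ is continuously differentiable and periodic in each
coordinate. There are $0 < \kappa \leq L < \infty$ such that $f_i =
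e^{-G_i}$, where $G_i$ is smooth and $\kappa I \leq \nabla^2G_i \leq LI$.
\end{condition}

We begin by defining localized versions of $f_i$. Fix $i$ and drop it from
the notation, writing $l = m_i$. Let $a > 0$, let $B$ be a symmetric
matrix such that $Q = aI + B$ is positive definite, and let $\mu \in
\R^l$. Consider the probability density
$$
\rho(u) = \exp\big(\theta'u - \tfrac12 u'Qu - G(u) - \Xi(Q,\theta)\big),
$$
where $\Xi$ normalizes and $\theta$ is chosen so that $\rho$ has mean
$\mu$. With $\Sigma$ the covariance matrix of $\rho$, put
$$
H = \Sigma^{-1} - Q, \qquad h(u) = \frac{\rho(u)}{\varphi_a(u - \mu)}.
$$
The symbol $\partial$ denotes the derivative with respect to $(a,B)$ in
the direction $(a, B + H)$, all other variables, including $\mu$, being
held fixed. In particular, $\partial Q = \Sigma^{-1}$.

\begin{lemma} \label{lem:kernel}
The vector $\theta$ exists and is unique, and $H$ and $h(u)$ are smooth
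functions of $(a,B,\mu,u)$. Moreover, the following statements hold.
\begin{enumerate}[label=(\alph*)]
\item $\kappa I \leq H \leq LI$.
\item $\nabla_\mu \log h(u) = (B+H)(u - \mu)$.
\item $\partial \log h(u) = -\frac12 (u-\mu)'(B+H)(u-\mu) + e'(u - \mu)$
for a vector $e$ not depending on $u$.
\item If $a \geq 1$ and $0 \leq B \leq L(a-1)I$, then $h(u) \leq
(1+L)^{l/2}\exp(-\kappa\|u - \mu\|^2/2)$.
\item Let $h_j$ correspond to $(a_j,B_j,\mu_j)$, where $a_j \to \infty$,
$B_j \geq 0$, $B_j/a_j \to \bar B$ and the $\mu_j$ are arbitrary. If $t_j
\to t$ in $\R^l$, then
$$
h_j(\mu_j + a_j^{-1/2}t_j) \to \det(I + \bar B)^{1/2}\exp(-t'\bar Bt/2).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta$ be arbitrary for the moment, let $U$ have density $\rho$ and
put $V = -\log\rho$. Integration by parts gives $E\,\nabla V(U) = 0$,
$\Cov(\nabla V(U),U) = I$ and $\Cov(\nabla V(U)) = E\,\nabla^2V(U) \leq Q
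+ LI$. The matrix Cauchy--Schwarz inequality and the Brascamp--Lieb bound
thus yield
$$
(Q + LI)^{-1} \leq \Sigma \leq (Q + \kappa I)^{-1}.
$$
Since $\nabla_\theta\Xi$ is the mean of $\rho$ and $\nabla^2_\theta\Xi =
\Sigma$, the mean is the gradient of a smooth strongly convex function of
$\theta$, and hence a diffeomorphism of $\R^l$. Smoothness follows from
the implicit function theorem, and (a) follows by inverting the display.

The Jacobian of $\mu \mapsto \theta$ is $\Sigma^{-1}$ and
$\nabla_\theta\log\rho(u) = u - \mu$. Hence $\nabla_\mu\log h(u) =
(\Sigma^{-1} - aI)(u - \mu)$, which is (b).

The function $\partial\log\rho(u)$ is a polynomial of degree two in $u$
with leading term $-u'\Sigma^{-1}u/2$, and it has mean zero under $\rho$.
Therefore, for some vector $e$,
$$
\partial\log\rho(u) = \tfrac l2 - \tfrac12(u-\mu)'\Sigma^{-1}(u-\mu) + e'(u-\mu).
$$
Subtracting $\partial\log\varphi_a(u-\mu) = l/2 - a\|u-\mu\|^2/2$ gives
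(c).

In (d), we have $\nabla^2V \leq a(1+L)I$. Expanding $V$ around its
minimizer and using $\int\rho = 1$, we get $\max\rho \leq
(a(1+L)/2\pi)^{l/2}$. This proves (d) for $\mu = u$. In general, we move
the mean along $u + t(\mu - u)$ for $0 \leq t \leq 1$. By (a) and (b), the
derivative of $\log h(u)$ in $t$ is at most $-\kappa t\|u - \mu\|^2$, and
(d) follows by integration.

For (v), let $\tilde\rho_j(t) = a_j^{-l/2}\rho_j(\mu_j + a_j^{-1/2}t)$, so
that $h_j(\mu_j + a_j^{-1/2}t) = \tilde\rho_j(t)/\varphi_1(t)$. The
density $\tilde\rho_j$ has mean zero and covariance matrix at most $I$.
Expanding $G$ to first order at $\mu_j$, we see that it is proportional to
$$
\exp\big(b_j't - \tfrac12t'(I + B_j/a_j)t - \tilde G_j(t)\big)
$$
for some vector $b_j$, where $0 \leq \tilde G_j(t) \leq L\|t\|^2/(2a_j)$
and $\|\nabla\tilde G_j(t)\| \leq L\|t\|/a_j$. As
$\nabla\log\tilde\rho_j$ has mean zero under $\tilde\rho_j$, we have $b_j
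= \int\tilde\rho_j\nabla\tilde G_j$ and so $\|b_j\| \leq Ll^{1/2}/a_j \to
0$. The normalizing constants converge by dominated convergence. Hence
$\tilde\rho_j$ converges locally uniformly to the density of
$N(0,(I+\bar B)^{-1})$, which proves (v).
\end{proof}

We restore the index $i$. A \emph{state} is a tuple $S = (a,B,c,w)$, where
$B = (B_1,\dots,B_k)$, $c = (c_1,\dots,c_k) \in \R^m$ and $w = (x,\mu) \in
\R^q \times \R^m$, subject to
\begin{equation} \label{eq:state}
a \geq 1, \qquad 0 \leq B_i \leq L(a-1)I \quad\text{for all } i.
\end{equation}
With $h_i$ and $H_i$ formed from $G_i$ and $(a,B_i,\mu_i)$, define
$$
F(S) = \log\int_{\R^q}\varphi_a(z - x)\prod_{i=1}^k h_i\big(T_i(z) - c_i\big)^{r_i}\,dz.
$$
Since $T$ is bounded, we may differentiate under the integral any number
of times, and $F$ is smooth on a neighborhood of the set of states. It is
periodic in $x$. We write $\nabla F$ and $\nabla^2F$ for the gradient and
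the Hessian \emph{with respect to $w$}, and $\partial F$ for the
derivative with respect to $(a,B)$ in the direction $(a,B+H)$, where $H =
(H_1,\dots,H_k)$.

At $a = 1$, the function $F$ is the quantity we want to bound. Indeed, if
$\int uf_i(u)\,\gamma(du) = 0$, then at $(a,B_i,\mu_i) = (1,0,0)$ we have
$\theta = 0$ and $h_i = f_i/\int f_i\,d\gamma$. If this holds for all $i$,
then
\begin{equation} \label{eq:start}
\exp F(1,0,c,0) = \frac{E\prod_i f_i(T_i(Z) - c_i)^{r_i}}{\prod_i(\int f_i\,d\gamma)^{r_i}}.
\end{equation}
For large $a$, we can bound $F$ from below on the graph of $T - c$.

\begin{lemma} \label{lem:end}
Suppose that $K > 0$. For every $\eta > 0$ there is $a^* > 1$ such that
$F(S) > \log K - \eta$ for all states with $a = a^*$ and $\mu = T(x) - c$.
\end{lemma}

\begin{proof}
Otherwise there are states $S^j$ with $a^j \to \infty$, $\mu^j = T(x^j) -
c^j$ and $F(S^j) \leq \log K - \eta$. By periodicity and
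\eqref{eq:state}, we may assume that $x^j \to x$ and $B_i^j/a^j \to \bar
B_i \geq 0$. We substitute $z = x^j + (a^j)^{-1/2}t$ in the integral. For
fixed $t$, we have $(a^j)^{1/2}(T_i(z) - c_i^j - \mu_i^j) \to DT_i(x)t$.
Lemma~\ref{lem:kernel}(e) and Fatou's lemma give
$$
\liminf_{j \to \infty} e^{F(S^j)} \geq \prod_i\det(I + \bar B_i)^{r_i/2}
\int\exp\Big(-\frac12\sum_i r_i\,t'DT_i(x)'\bar B_iDT_i(x)t\Big)\gamma(dt).
$$
By \eqref{eq:K} the right-hand side is at least $K$, a contradiction.
\end{proof}

The next lemma is the heart of the argument.

\begin{lemma} \label{lem:index}
If $\nabla F(S) = 0$ and $\partial F(S) > 0$ at a state $S$, then
$\nabla^2F(S)$ has at least $m+1$ negative eigenvalues, counted with
multiplicity.
\end{lemma}

\begin{proof}
Let $\ell(z)$ be the logarithm of the integrand defining $F$. In this
proof, expectations refer to the probability density $e^{\ell(z) - F}$.
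Put $\xi = (z,T(z) - c) \in \R^{q+m}$ and
$$
W = \diag\big(aI,\ r_1(B_1+H_1),\dots,r_k(B_k+H_k)\big),
$$
where the first block has size $q$. This matrix does not depend on $z$,
and it is positive definite by \eqref{eq:state} and
Lemma~\ref{lem:kernel}(a). Parts (b) and (c) of that lemma give
$$
\nabla\ell = W(\xi - w), \qquad
\partial\ell = \tfrac q2 - \tfrac12(\xi - w)'W(\xi - w) + e'(\xi - w)
$$
for a vector $e$ not depending on $z$. Since $\nabla F = E\,\nabla\ell$,
the assumption $\nabla F = 0$ means that $E\,\xi = w$. Let $\Gamma =
\Cov(\xi)$. The entries of $\nabla^2\ell + W$ are linear forms in $\xi -
w$, so $E\,\nabla^2\ell = -W$. It follows that
\begin{align*}
\nabla^2F & = \Cov(\nabla\ell) + E\,\nabla^2\ell
= W^{1/2}\big(W^{1/2}\Gamma W^{1/2} - I\big)W^{1/2}, \\
\partial F & = E\,\partial\ell = \tfrac12\big(q - \tr(W^{1/2}\Gamma W^{1/2})\big).
\end{align*}
As $\partial F > 0$, the positive semidefinite matrix $W^{1/2}\Gamma
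W^{1/2}$ has trace less than $q$. Hence at most $q-1$ of its $q+m$
eigenvalues are at least one, and at least $m+1$ are less than one. The
claim follows from Sylvester's law of inertia.
\end{proof}

To choose directions of negative curvature continuously along a sphere, we
need a general position statement.

\begin{lemma} \label{lem:generic}
Let $\Omega \subseteq \Sph^m$ be compact, and let $A:\Omega \to \R^{l
\times l}$ and $g:\Omega \to \R^l$ be Lipschitz. Suppose that, for some $b
> 0$, every $A(\omega)$ is symmetric with at least $m+1$ eigenvalues in
$[b,\infty)$. Then for every $\delta > 0$ there is an $l \times (m+1)$
matrix $\Delta$ with $\|\Delta\| \leq \delta$ such that
$A(\omega)(\Delta\omega - g(\omega)) \neq 0$ for all $\omega \in \Omega$.
\end{lemma}

\begin{proof}
Draw $\Delta$ uniformly from the ball of radius $\delta$ in the Frobenius
norm. The law of $\Delta\omega$ does not depend on $\omega \in \Sph^m$,
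and it has a bounded density with bounded support. For small $t > 0$,
cover $\Omega$ by $O(t^{-m})$ balls of radius $t$ with centers in
$\Omega$. If the map in question has a zero, then by the Lipschitz
property its norm is $O(t)$ at one of the centers $\omega$. This confines
the projection of $\Delta\omega$ onto the span of $m+1$ leading
eigenvectors of $A(\omega)$ to a fixed ball of radius $O(t)$, an event of
probability $O(t^{m+1})$ uniformly in $\omega$. So a zero exists with
probability $O(t)$. Letting $t \to 0$ shows that almost every $\Delta$
will do.
\end{proof}

We can now carry a sphere of states from $a = 1$ to an arbitrarily large
value of $a$ while hardly increasing $F$.

\begin{proposition} \label{prop:deform}
For every $\tau \in \R$ there is $Y > \sup_z\|T(z)\|$ with the following
property. Let $c:\Sph^m \to \R^m$ be Lipschitz with $F(1,0,c(\omega),0)
\leq \tau$ for all $\omega$, and let $a^* > 1$ and $\eta > 0$. Then there
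is a continuous family of states $(a^*,B(\omega),c(\omega),w(\omega))$,
$\omega \in \Sph^m$, on which $F \leq \tau + \eta$, such that
\begin{enumerate}[label=(\alph*)]
\item $w(\omega) = 0$ whenever $\|c(\omega)\| \geq Y$;
\item $w$ is odd if $T$ is odd, all $f_i$ are even and $c \equiv 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Constants.} By Lemma~\ref{lem:kernel}(d) and the boundedness
of $T$, we have $F \to -\infty$ as $\|\mu + c\| \to \infty$, uniformly
over all states. Choose $Y > \sup_z\|T(z)\| + 2$ such that
\begin{equation} \label{eq:far}
F(S) \leq \tau \quad\text{whenever } \|\mu + c\| \geq Y - 2.
\end{equation}
Let $\St$ be the set of states with $a \leq a^*$, $c \in c(\Sph^m)$ and
$\|\mu + c\| \leq Y$. It is compact modulo the periods in $x$, so that
each derivative of $F$ is bounded on it. Put $\eta_0 = \eta/(2a^*)$, and
let $\nu(S)$ be the $(m+1)$-th largest eigenvalue of $-\nabla^2F(S)$.
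There is $R_1 \geq 1$ such that every $S \in \St$ satisfies
$$
\partial F - R_1\|\nabla F\|^2 \leq \eta_0 \qquad\text{or}\qquad \nu \geq 3/R_1.
$$
If not, then letting $R_1 \to \infty$ and using compactness, we would find
a state with $\nabla F = 0$, $\partial F \geq \eta_0$ and $\nu \leq 0$,
contradicting Lemma~\ref{lem:index}. For every state, define
$$
\chi = \min\{1,(R_1\nu - 2)_+\}, \qquad
A = \big(-\nabla^2F - R_1^{-1}I\big)_+, \qquad
\psi = \min\{1,(Y - \|\mu + c\|)_+\}.
$$
Here the positive part of a symmetric matrix is obtained by setting its
negative eigenvalues to zero. This is the Frobenius projection onto the
positive semidefinite cone, so $\chi$, $A$ and $\psi$ are all locally
Lipschitz in $S$. Since $\chi = 1$ when $\nu \geq 3/R_1$, and $\partial F$
is bounded on $\St$, we can choose $R_2 > 0$ such that
\begin{equation} \label{eq:drift}
\partial F - R_1\|\nabla F\|^2 - \frac{R_2^2\chi^2}{2R_1} \leq \eta_0
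\quad\text{on } \St.
\end{equation}
Finally, let $N$ be a large integer and define $\delta > 0$ by
$(1+\delta)^N = a^*$. Then $N\delta \leq a^*$.

We construct Lipschitz families $S_j(\omega)$ of states, $j = 0,\dots,N$,
with first component $(1+\delta)^j$ and third component $c(\omega)$, such
that
\begin{equation} \label{eq:induct}
F(S_j(\omega)) \leq \tau + 2j\delta\eta_0 \quad\text{for all } \omega \in \Sph^m.
\end{equation}
The family $S_N$ then satisfies $F \leq \tau + \eta$. We start from
$S_0(\omega) = (1,0,c(\omega),0)$. Suppose that $S_j = (a,B,c,w)$ has been
constructed for some $j < N$. We regard $g = \nabla F$, $\nabla^2F$,
$\nu$, $\chi$, $A$, $\psi$ and $H$ as Lipschitz functions of $\omega$ by
evaluating them at $S_j(\omega)$.

\emph{Step 2: A direction of negative curvature.} On the compact set
$\Omega = \{\omega : \nu \geq 2/R_1\}$, the matrix $A$ has at least $m+1$
eigenvalues in $[1/R_1,\infty)$. By Lemma~\ref{lem:generic} there is a
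matrix $\Delta$ with $\|\Delta\| \leq \delta$ such that $\zeta =
A(\Delta\omega - g)$ has no zero on $\Omega$. Put $v =
\chi\zeta/\|\zeta\|$ on $\Omega$ and $v = 0$ elsewhere. This map is
Lipschitz: $\chi$ vanishes outside $\Omega$, so for non-empty $\Omega$ we
have $v = \chi\zeta/\max\{\|\zeta\|,\min_\Omega\|\zeta\|\}$ on all of
$\Sph^m$. We claim that
\begin{equation} \label{eq:v}
\|v\| = \chi \leq 1, \qquad v'\nabla^2F\,v \leq -\chi^2/R_1, \qquad g'v \leq \delta.
\end{equation}
The first statement is clear. The second holds because $v$ lies in the
range of $A$, which is spanned by eigenvectors of $\nabla^2F$ with
eigenvalues below $-1/R_1$. The third follows from $A \geq 0$, since
$$
g'\zeta = (\Delta\omega)'\zeta - (\Delta\omega - g)'A(\Delta\omega - g)
\leq \delta\|\zeta\|.
$$

\emph{Step 3: The update.} Define
$$
S_{j+1} = \Big((1+\delta)a,\ \ B + \delta(B+H),\ \ c,\ \
w + \psi\,\big(R_2\delta^{1/2}v - R_1\delta g\big)\Big).
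$$
This family is Lipschitz in $\omega$. It consists of states, because by
Lemma~\ref{lem:kernel}(a)
$$
0 \leq (1+\delta)B_i + \delta H_i \leq \big((1+\delta)L(a-1) + \delta L\big)I
= L\big((1+\delta)a - 1\big)I.
$$
If $\psi \neq 0$, then $S_j \in \St$. Hence, for $N$ large enough, $w$
moves by a distance of at most one.

Fix $\omega$. If $\|\mu + c\| > Y - 1$ at $S_j$, then $F(S_{j+1}) \leq
\tau$ by \eqref{eq:far}. Otherwise $\psi = 1$, and the segment from $S_j$
to $S_{j+1}$ lies in $\St$, because the constraints \eqref{eq:state} are
convex. The increment of $(a,B)$ is $O(\delta)$ and that of $w$ is
$O(\delta^{1/2})$. Taylor's theorem, \eqref{eq:v} and \eqref{eq:drift}
give
\begin{align*}
F(S_{j+1}) - F(S_j) & = \delta\,\partial F + R_2\delta^{1/2}g'v
- R_1\delta\|g\|^2 + \tfrac12R_2^2\delta\,v'\nabla^2F\,v + O(\delta^{3/2}) \\
& \leq \delta\eta_0 + O(\delta^{3/2}).
\end{align*}
The implied constants depend only on the dimensions, on $a^*$, $L$, $R_1$,
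$R_2$, and on bounds for the first three derivatives of $F$ on $\St$. In
particular, they do not depend on $N$, $j$, $\omega$ or the Lipschitz
constant of $S_j$. So if $N$ was chosen large enough, the right-hand side
is at most $2\delta\eta_0$, and \eqref{eq:induct} holds for $j+1$.

\emph{Step 4: Properties (a) and (b).} If $\|c(\omega)\| \geq Y$, then by
induction $w(\omega) = 0$ and $\psi = 0$ in every step, which is (a).
Under the assumptions of (b), $h_i(u)$ is unchanged when $(u,\mu_i)$ is
replaced by $(-u,-\mu_i)$. Hence $F(a,B,0,w)$ and $H$ are even in $w$.
Suppose that $B$ is even and $w$ is odd in $\omega$ at step $j$, as is the
case for $j=0$. Then $g$ is odd, while $\nu$, $\chi$, $A$, $\psi$ and $H$
are even. So $\zeta$ and $v$ are odd, and at step $j+1$ again $B$ is even
and $w$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BL} under Condition~\ref{cond:reg}]
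We may assume that $K > 0$. Let $\eta > 0$ and take $a^*$ from
Lemma~\ref{lem:end}.

Suppose first that $T$ is odd and all $f_i$ are even, so that
\eqref{eq:start} holds. We apply Proposition~\ref{prop:deform} with $\tau
= F(1,0,0,0)$ and $c \equiv 0$. The map $\omega \mapsto \mu(\omega) -
T(x(\omega))$ from $\Sph^m$ to $\R^m$ is continuous and odd, so it has a
zero. At this zero, Lemma~\ref{lem:end} gives $\log K - \eta < \tau +
\eta$. As $\eta$ was arbitrary, $\tau \geq \log K$, which is \eqref{eq:BL}
with $c = 0$.

In the general case, the function $t \mapsto \int f_i(u - t)\,\gamma(du) =
\int f_i(u)\varphi_1(u+t)\,du$ is smooth, positive and tends to zero at
infinity, so it attains its maximum. We may replace $f_i$ by a maximizing
translate, since this does not decrease the right-hand side of
\eqref{eq:BL} and only shifts $c_i$ on the left. The first-order condition
then reads $\int uf_i(u)\,\gamma(du) = 0$, so \eqref{eq:start} holds. Let
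$\tau = \max_c F(1,0,c,0)$. The maximum exists because the function is
continuous and tends to $-\infty$ as $\|c\| \to \infty$.

Apply Proposition~\ref{prop:deform} with this $\tau$ and $c(\omega) =
Y(\omega_1,\dots,\omega_m)'$. The latter map identifies the hemisphere
$\{\omega_{m+1} \geq 0\}$ with the closed ball of radius $Y$ in $\R^m$. We
may therefore regard $x$ and $\mu$ as continuous functions of $c$ on this
ball, and we put $\Psi(c) = c + \mu(c) - T(x(c))$. On the boundary we have
$w = 0$, and so $c'\Psi(c) = Y^2 - c'T(0) > 0$. Thus $\Psi$ has a zero,
where Lemma~\ref{lem:end} again gives $\log K - \eta < \tau + \eta$. Hence
$\tau \geq \log K$, which is \eqref{eq:BL}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BL} in general]
We may assume that the right-hand side of \eqref{eq:BL} is positive. For
integers $j \geq 1$, let
$$
T^j(z) = T\big(j\sin(z_1/j),\dots,j\sin(z_q/j)\big).
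$$
These maps are continuously differentiable and periodic, they are odd if
$T$ is, and they converge to $T$ pointwise. By the chain rule and
\eqref{eq:det}, the constant \eqref{eq:K} for $T^j$ is at least $K$.

Next we approximate $f = f_i$. The function $G = -\log f$ is proper,
convex, lower semicontinuous and tends to infinity at infinity. Its Moreau
envelopes $g_j(u) = \min_t\{G(t) + j\|u - t\|^2\}$ are finite and convex,
tend to infinity at infinity, and increase pointwise to $G$. Moreover,
$g_j - j\|\cdot\|^2$ is concave, being an infimum of affine functions. Let
$\vartheta_j$ be a smooth even probability density supported in the ball
of radius $1/j$, and put
$$
G^j(u) = (g_j * \vartheta_j)(u) + \|u\|^2/j, \qquad f^j = e^{-G^j}.
$$
Then $G^j$ is smooth, it is even if $f$ is, and $(2/j)I \leq \nabla^2G^j
\leq (2j + 2/j)I$. Jensen's inequality, applied to $g_j$ and to $g_j -
j\|\cdot\|^2$, gives
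$$
g_j(u) \leq G^j(u) \leq g_j(u) + (1 + \|u\|^2)/j.
$$
Hence $f^j \to f$ pointwise, and all $f^j$ are dominated by the bounded
function $e^{-g_1}$, which vanishes at infinity. If $u_j \to u$, then
$\liminf_j G^j(u_j) \geq g_l(u)$ for every $l$, so that
\begin{equation} \label{eq:usc}
\limsup_{j \to \infty} f^j(u_j) \leq f(u).
\end{equation}

By the case already proved, there are $c^j \in \R^m$, equal to zero in the
symmetric case, with
$$
E\prod_i f_i^j\big(T_i^j(Z) - c_i^j\big)^{r_i} \geq
K\prod_i\Big(\int f_i^j\,d\gamma\Big)^{r_i}.
$$
The right-hand side converges to that of \eqref{eq:BL}, which is positive.
The sequence $c^j$ is bounded, since otherwise the left-hand side would
tend to zero along a subsequence by dominated convergence. We pass to a
subsequence with $c^j \to c$. Now \eqref{eq:usc} and the reverse Fatou
lemma yield \eqref{eq:BL}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
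For $A_1,A_2 \geq 0$, applying \eqref{eq:det} with $\Delta = (I +
A_1)^{-1/2}$ gives $\det(I + A_1 + A_2) \leq \det(I + A_1)\det(I + A_2)$.
If the $T_i$ are continuously differentiable contractions, this and
another use of \eqref{eq:det} show that
$$
\det\Big(I + \sum_i DT_i'B_iDT_i\Big) \leq \prod_i\det(I + DT_i'B_iDT_i)
\leq \prod_i\det(I + B_i).
$$
So $K \geq 1$ for $r_1 = \dots = r_k = 1$. We may assume that all
$\gamma(M_i)$ are positive. For compact $M_i$, both parts of the theorem
now follow from Theorem~\ref{thm:BL} with $f_i$ the indicator of $M_i$.

A general contraction $T_i$ is the pointwise limit of the smooth
contractions $T_i * \vartheta_j$, which are odd if $T_i$ is. The last
paragraph of the preceding proof applies with $f_i^j = f_i$, since
\eqref{eq:usc} holds for indicators of closed sets. Finally, a symmetric
convex set $M_i$ contains compact sets $A$ of measure arbitrarily close to
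$\gamma(M_i)$, and then it contains the compact symmetric convex sets
$\conv(A \cup -A)$. This removes compactness in (a).
\end{proof}

\subsection{Proofs for Section~\ref{sec:construct}}

Put $\tilde M = \sigma^{-1}C_n^{1/2}M$, so that $\gamma(\tilde M) = P(\uLS
\in M)$.

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}]
By Theorem~\ref{thm:main}(b), for each $\beta$ there is a $c$ with
$P(T_\beta(Z_n) - c \in \tilde M) \geq \gamma(\tilde M)$. By
\eqref{eq:prox}, this event equals $\{\beta^* \in \betaL - n^{-1/2}M\}$
for $\beta^* = \beta + \sigma(nC_n)^{-1/2}c$.

For the upper bound, let $\beta = (t,\dots,t)'$ with $t \to \infty$. With
probability tending to one, all components of $\betaLS -
(X'X)^{-1}\lambda_n$ are positive. This vector then satisfies the
optimality conditions of the Lasso, so that
\begin{equation} \label{eq:shift}
P_\beta\big(\hat u_n = \uLS - n^{-1/2}C_n^{-1}\Lambda_n\iota\big) \to 1,
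\qquad \iota = (1,\dots,1)'.
\end{equation}
By \cite{And55}, $P(\uLS - c \in M) \leq P(\uLS \in M)$ for all $c$. Hence
the coverage probability of any non-random target is at most $P(\uLS \in
M) + o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rep}]
Let $\tilde Z_n$ be the counterpart of $Z_n$ for the second sample. The
vectors $Z_\pm = (Z_n \pm \tilde Z_n)/\sqrt2$ are independent and standard
Gaussian. For fixed $z_+$, the map
$$
z_- \mapsto \frac1{\sqrt2}\left[T_\beta\Big(\frac{z_+ + z_-}{\sqrt2}\Big)
- T_\beta\Big(\frac{z_+ - z_-}{\sqrt2}\Big)\right]
$$
is an odd contraction. The event in the proposition says that its value at
$(Z_+,Z_-)$ lies in $\tilde M$. Conditioning on $Z_+$ and applying
Theorem~\ref{thm:main}(a) gives the lower bound. The upper bound follows
from \eqref{eq:shift} for both samples, since the shifts cancel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
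Let $\beta \in \Theta_s$, $J_0 = \supp\beta$ and $W_n = C_n\uLS$. For $w
\in \R^p$, define
$$
U(w) = \argmin_{u \in \R^p}\ u'C_nu - 2u'w +
2n^{-1/2}\sum_{j \notin J_0}\lambda_{n,j}|u_j|.
$$
Then $U(W_n)$ is the scaled error of the Lasso that leaves the components
in $J_0$ unpenalized. The penalty of that estimator is even around
$\beta$. By \eqref{eq:prox}, $U(W_n) = \sigma C_n^{-1/2}T(Z_n)$ for an odd
contraction $T$, and Theorem~\ref{thm:main}(a) gives $P(U(W_n) \in M) \geq
P(\uLS \in M)$. It therefore suffices to show that for every value of the
data
\begin{equation} \label{eq:bias}
\hat u_n - U(W_n) \in \B_s.
\end{equation}

The optimality conditions for the Lasso read $W_n - C_n\hat u_n =
n^{-1/2}\Lambda_n(d + \tilde d)$, where $d \in [-1,1]^p$ is supported in
$J_0$ and $\tilde d$ is a subgradient of $u \mapsto \sum_{j \notin
J_0}|u_j|$ at $\hat u_n$. They show that $\hat u_n = U(W_n -
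n^{-1/2}\Lambda_nd)$. For any $w$, the optimality conditions for $U(w)$
give
$$
U(w) = C_{n,J}^-\big(w - n^{-1/2}\Lambda_n\bar d\big)
$$
with $J = J_0 \cup \supp U(w)$ and some $\bar d \in \{-1,0,1\}^p$. So the
continuous path $t \mapsto U(W_n - tn^{-1/2}\Lambda_nd)$, $0 \leq t \leq
1$, agrees at each point with one of finitely many affine functions of
$t$. It is therefore piecewise affine, with slopes of the form
$-n^{-1/2}C_{n,J}^-\Lambda_nd$, where $J \supseteq J_0$. As $-d$ is a
convex combination of sign vectors with support $J_0$, all these slopes
lie in $\B_s$. Integrating over $t$ gives \eqref{eq:bias}.

For the last claim, it suffices by convexity to consider the points $z =
n^{-1/2}C_{n,J}^-\Lambda_nd$ that generate $\B_s$. For these, $z'C_nz =
d'\Lambda_nC_{n,J}^-\Lambda_nd/n$, and $\|C_{n,J}^-\| \leq \|C_n^{-1}\|$.
\end{proof}

\subsection{Proofs for Section~\ref{sec:ext}}

\begin{proof}[Proof of Corollary~\ref{cor:var}]
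The estimator $\hat\sigma$ is independent of $\betaLS$, and $\betaL$ is a
function of $\betaLS$ and $\lambda_n$. We condition on $\hat\sigma$, apply
Theorem~\ref{thm:sparse} to the set $\hat\sigma M$, and take expectations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tuning}]
Let $U^{(i)}$ be the map from the proof of Theorem~\ref{thm:sparse} for
the $i$-th tuning vector. Theorem~\ref{thm:main}(a), applied to the $k$
corresponding odd contractions, shows that $U^{(i)}(W_n) \in M$ for all
$i$ with probability at least $P(\uLS \in M)^k \geq 1 - \alpha$. On this
event, all $k$ regions cover $\beta$ by \eqref{eq:bias}.
\end{proof}

\subsection{Proofs for Section~\ref{sec:asymp}}

\begin{proof}[Proof of Corollary~\ref{cor:asymp}]
The relations \eqref{eq:prox} and \eqref{eq:bias} do not use normality.
The law of $Z_n$ does not depend on $\beta$ and converges to $N(0,I)$. By
Skorokhod's theorem we may assume that $Z_n \to Z \sim N(0,I)$ almost
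surely. For $\delta > 0$, let $M_\delta$ be the set of points whose closed
$\delta$-neighborhood lies in $M$. It is compact, convex and symmetric.
Outside an event of probability $o(1)$, we have
$$
\|\sigma C_n^{-1/2}(T(Z_n) - T(Z))\| \leq \sigma\|C_n^{-1/2}\|\,\|Z_n - Z\| \leq \delta
$$
for all contractions $T$ simultaneously. We apply Theorem~\ref{thm:main}
to $Z$ and $\sigma^{-1}C_n^{1/2}M_\delta$, as in the proofs of
Theorems~\ref{thm:pseudo} and \ref{thm:sparse}. This bounds both infima
from below by $P(\sigma C_n^{-1/2}Z \in M_\delta) - o(1)$, which tends to
$P(\hat u \in M_\delta)$. As $\delta \to 0$, the sets $M_\delta$ increase
to the interior of $M$, and the boundary of $M$ is a null set.
\end{proof}

\end{document}
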